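\documentclass[10pt,reqno,oneside]{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Op}{Op}
\def\les{\lesssim}
\def\bp{\bar\partial}
\def\pa{\partial}
\def\pt{\partial_t}
\def\RR{\mathbb R}
\def\TT{\mathbb T}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cO{\mathcal O}
\def\cP{\mathcal P}
\def\cQ{\mathcal Q}
\def\cR{\mathcal R}
\def\cS{\mathcal S}
\def\av#1{[\![#1]\!]}

\title[The Sobolev threshold for a compressible liquid]{The sharp Sobolev threshold for the free boundary compressible Euler equations of a liquid}
\author{Claude}
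\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the three-dimensional compressible Euler equations for a liquid with a free surface and no surface tension. Under the Rayleigh--Taylor sign condition, we prove a~priori estimates with the velocity and the surface in $H^s$, $5/2<s\le3$, the density in $H^3$, and the divergence of the velocity in $H^2$. Compatible $H^3$ data have a unique local solution. The exponent $3$ is optimal: for every $5/2<s<3$ there is norm inflation in $H^s$, caused by a parametric resonance between a focused sound wave and surface waves.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A compressible liquid which occupies a moving region $\Omega(t)$ in three dimensions obeys
\begin{equation}\label{euler}
\rho(\pt v+v\cdot\nabla v)+\nabla p=0,\qquad \pt\rho+\dive(\rho v)=0,\qquad p=\rho^\gamma-1,
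\end{equation}
where $v$, $\rho$, and $p$ are the velocity, density, and pressure, and $\gamma>1$. The free surface $\Gamma(t)$ moves with the fluid and $p=0$ there, so the density stays positive up to the boundary. We assume the Rayleigh--Taylor sign condition $-\pa p/\pa n>0$ on $\Gamma(0)$. The question addressed here is how much Sobolev regularity of the data is needed to control the solution for a short time.

Local existence is due to Lindblad \cite{L}. Other constructions and estimates without loss of derivatives were given in \cite{T,CHS,LL,GLL,WZZ,LZ1}. Li \cite{Li} derived a~priori estimates for a flat initial surface and the initial density $2-x_3$, with an energy which contains the $H^4$ norms of $v$ and $\dive v$. The lowest regularity known to us is in the recent work of T.~Luo and R.~Zhang \cite{LZ2}. They prove Hadamard well-posedness in bounded domains for
\[
v,\ \Gamma\in H^s,\qquad \rho\in H^{s+1/2},\qquad \dive v\in H^{s-1/2},\qquad s>3 .
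\]
For an incompressible liquid the condition $s>5/2$ suffices \cite{ABZ,WZZZ,IPTT}, as it does for a compressible fluid without boundary. Whether this threshold can be reached for a compressible liquid is left open in \cite{LZ2}.

We answer this question at the level of a~priori estimates. We use the geometry of \cite{Li}, but allow any initial graph and any initial density satisfying the sign condition. The velocity and the surface can be taken in $H^s$ for any $s\in(5/2,3]$, provided that $\rho\in H^3$ and $\dive v\in H^2$ (Theorem~\ref{T1}). The last two requirements cannot be lowered (Theorem~\ref{T2}). In particular, the a~priori estimate holds in $H^3$ and fails in $H^s$ for $5/2<s<3$.

The mechanism behind the exponent $3$ is as follows. Surface waves solve, to leading order, $\pt^2\psi+a|\bp|\psi=0$, where $a$ is the Taylor coefficient. A packet with wave number $\mu^2$ has time frequency $\mu$ and speed $1/(2\mu)$, so it stays in a disk of radius $1/\mu$ for a unit time. A train of sound waves of frequency $2\mu$ and unit $H^\sigma$ norm, focused on this disk, modulates $a$ with amplitude $\mu^{2-\sigma}$. The packet then grows at the rate $\mu^{3-\sigma}$. This is a localized Faraday instability \cite{BU}. Resonant triads of acoustic and gravity waves are known in the physical literature \cite{KA}, and resonant coefficients were used to prove ill-posedness of linear wave equations in \cite{CDS}.

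The main difficulty in the positive direction is that the usual energy estimate requires the material derivative of $a$ to be in $L^1_tL^\infty_x$, whereas the trace theorem only places it in $L^\infty_tH^{1/2}_x$. We gain half a derivative from the hidden regularity of the Dirichlet wave equation \cite{LLT}, and slightly more in the region where that equation is elliptic. This still misses $L^\infty$ by a logarithm. The logarithm is removed by using the adiabatic invariant of the surface waves in place of their energy, with a correction of the type introduced by Tarama \cite{Ta} (see also \cite{CDFM}). The reduction to an equation on the surface uses Alinhac's good unknown \cite{Al}, in the spirit of \cite{ABZ}.

Section~\ref{s2} contains the formulation and the results. Sections~\ref{s3} and~\ref{s4} treat the vorticity and the acoustic variables, Section~\ref{s5} the Taylor coefficient, and Section~\ref{s6} the surface. We close the estimates in Section~\ref{s7}, construct $H^3$ solutions in Section~\ref{s8}, and prove norm inflation in Section~\ref{s9}. Auxiliary inequalities are in Appendix~\ref{sA}.

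\section{Eulerian formulation and the main results}\label{s2}

\subsection{The domain and the equations}
Let $\Omega(t)=\{(x',x_3):x'\in\TT^2,\ 0<x_3<\psi(t,x')\}$ and $\Gamma(t)=\{x_3=\psi\}$, where $\TT^2=\RR^2/\mathbb Z^2$. We write $\bp=(\pa_1,\pa_2)$, $\zeta=\bp\psi$, $N=(-\zeta,1)$, and $D_t=\pt+v\cdot\nabla$. In terms of the enthalpy $h=\frac{\gamma}{\gamma-1}(\rho^{\gamma-1}-1)$ and the sound speed $c$, given by $c^2=\gamma+(\gamma-1)h$, the problem reads
\begin{equation}\label{E}
\begin{aligned}
&D_tv+\nabla h=0,\qquad D_th+c^2\dive v=0&&\text{in }\Omega(t),\\
&h=0,\qquad \pt\psi=v\cdot N&&\text{on }\Gamma(t),\\
&v_3=0&&\text{on }\{x_3=0\}.
\end{aligned}
\end{equation}
The Taylor coefficient is $a=-\pa_3h|_\Gamma$. Functions on $\Gamma$ are regarded as functions of $(t,x')$. On them $D_t$ acts as
\[
D=\pt+V\cdot\bp,\qquad V=(v_1,v_2)|_\Gamma .
\]

\subsection{The initial data}
Eliminating time derivatives by \eqref{E}, we may write $D_t^kh$ and $D_t^kv_3$ as expressions $\cC_k$ and $\cC_k'$ in the spatial derivatives of $(v,h)$. The data are \emph{compatible up to order $n$} if $\cC_k=0$ on $\Gamma$ and $\cC_k'=0$ on $\{x_3=0\}$ for $0\le k\le n$. They are \emph{compatible} if this holds for all $n$.

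We use the classical local existence theorem in the following qualitative form: \emph{smooth compatible data with $\psi,\rho,a>0$ generate a smooth solution on some time interval.} This is the theorem of \cite{L} (see also \cite{T,CHS,WZZ}). It is stated there for a domain diffeomorphic to a ball. Since the speed of propagation is finite, the statement is local, and it applies to our domain with \cite{Sc} used near the bottom. The a~priori estimates do not rely on it.

\subsection{Notations}
The norms of $H^r(\Omega(t))$ and $H^r(\TT^2)$ are $\|\cdot\|_r$ and $|\cdot|_r$. Sobolev, interpolation, and product inequalities on $\Omega(t)$ are obtained from Stein's extension operator, so their constants depend only on the Lipschitz norm and the minimum of $\psi$. A prime denotes the horizontal part of a vector.

We set $\tilde f(x',z)=f(x',\psi(x')+z)$ on the layer $\cS=\TT^2\times(-d,0)$, where $d>0$ is a small constant fixed in Section~\ref{s5}. Let $u=\tilde v$ and $u(0)=u|_{z=0}$. Then $\nabla$ and $D_t$ become
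\begin{equation}\label{flat}
\nabla_\psi=(\bp-\zeta\pa_z,\pa_z),\qquad \cD=D+(u-u(0))\cdot\nabla_\psi .
\end{equation}
Also $D\psi=u_3(0)$ and $D\zeta=N\cdot\bp u(0)$.

Let $P_k$, $k\ge0$, be the Littlewood--Paley projections in $x'$, and let $P_k^+=\sum_{|j-k|\le3}P_j$ and $S_k=\sum_{j<k-3}P_j$. We use Bony's decomposition in the form
\begin{equation}\label{bony}
P_k(fg)=P_k(fP_k^+g)+P_k(P_k^+f\,S_kg)+\sum_{j>k+3}P_k(P_j^+f\,P_jg).
\end{equation}
Kernel bounds give, for $0<\theta\le1$ and $p\le q$,
\begin{equation}\label{ker}
\|[P_k,f]\|_{L^2\to L^2}\les2^{-k\theta}\|f\|_{C^{0,\theta}},\qquad
\|[P_k,D]\|_{L^p\to L^q}\les2^{2k(1/p-1/q)}\|\bp V\|_{L^\infty}.
\end{equation}

\subsection{Main results}
Define
\[
E_{s,\sigma}=1+\|v\|_s+|\psi|_s+\|h\|_\sigma+\|\dive v\|_{\sigma-1},\qquad
K=\sup\frac1\psi+\sup\frac1\rho+\sup\frac1a ,
\]
with $K=\infty$ unless $\psi,\rho,a>0$.

\begin{Theorem}\label{T1}
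Let $\gamma>1$, $5/2<s\le3$, and $M\ge1$. There exist $T,C>0$, depending only on $\gamma,s,M$, such that every smooth solution of \eqref{E} on $[0,T']$, $T'\le T$, with $E_{s,3}(0)+K(0)\le M$ satisfies
\[
\sup_{[0,T']}\,(E_{s,3}+K)\le C .
\]
Moreover, smooth compatible data with $E_{s,3}(0)+K(0)\le M$ generate a smooth solution on all of $[0,T]$.
\end{Theorem}

\begin{Corollary}\label{C1}
Let the data $(v,h,\psi)(0)$ belong to $H^3$, be compatible up to order two, and satisfy $K(0)<\infty$. Then \eqref{E} has a unique Lipschitz solution with $\sup_{[0,T]}(E_{3,3}+K)<\infty$, where $T>0$ depends only on $\gamma$ and $E_{3,3}(0)+K(0)$.
\end{Corollary}

\begin{Theorem}\label{T2}
Let $\gamma>1$. There is a smooth solution $(v^\circ,h^\circ,\psi^\circ)$ of \eqref{E} on an interval $[0,T_0]$, defined in a neighborhood of its fluid domain, and a constant $K^\circ$, with the following property. For all $5/2<s\le\sigma<3$, $T\in(0,T_0]$, and $\varepsilon>0$, there exists a smooth solution on $[0,T_0]$ with $K\le K^\circ$ such that
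\[
\|v-v^\circ\|_s+|\psi-\psi^\circ|_s+\|h-h^\circ\|_\sigma+\|\dive(v-v^\circ)\|_{\sigma-1}\le\varepsilon\quad\text{at }t=0,
\]
while $|\psi(T)|_s\ge1/\varepsilon$.
\end{Theorem}

Thus Theorem~\ref{T1} is false with $E_{s,\sigma}$ in place of $E_{s,3}$ whenever $5/2<s\le\sigma<3$. We do not prove continuity of the flow in the strong $H^3$ topology, construct rough solutions for $s<3$, or propagate $E_{s,\sigma}$ for non-integer $\sigma>3$.

Both theorems rest on the following tame estimate.

\begin{Proposition}\label{P}
Let $s_0>5/2$, let $m\ge3$ be an integer, and let $m-1/2<s\le m$. Suppose that a smooth solution on $[0,T]$, $T\le1$, satisfies
\begin{equation}\label{A}
\sup_{[0,T]}\,(E_{s_0,s_0}+K)+\|h(0)\|_3+\|\dive v(0)\|_2\le A .
\end{equation}
Then $\sup_{[0,T]}E_{s,m}\le CE_{s,m}(0)$, where $C$ depends only on $A,\gamma,s_0,s$.
\end{Proposition}

In Sections~\ref{s3}--\ref{s6} and in the appendix we assume \eqref{A}, and implicit constants depend on $A,\gamma,s_0,s$. After decreasing $s_0$, we have $s_0=5/2+\delta$ with $0<\delta\le1/4$ and $s\ge m-1/2+\delta$. Note that $v$ and $h$ are uniformly Lipschitz, $\zeta$ is bounded in $C^{1/2+\delta}$, and $D\zeta$ is bounded. We write $E(t)=\sup_{[0,t]}E_{s,m}$.

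\section{Curl estimates}\label{s3}

\begin{Lemma}\label{Lcurl}
We have $\|\curl v(t)\|_{s-1}\les E(0)+\int_0^tE$.
\end{Lemma}

\begin{proof}
The vorticity $\omega$ solves $D_t\omega=F:=\omega\cdot\nabla v-\omega\dive v$, where $\|F\|_{L^\infty}\les1$ and $\|F\|_{s-1}\les E$. Extend $v$, $F$, and $\omega(0)$ to $\TT^2\times\RR$ and solve the transport equation there. The solution is bounded, and it equals $\omega$ in $\Omega(t)$ because the domain is carried by $v$. The lemma follows from Gronwall's inequality and the standard commutator estimate (see \cite[Chapter~2]{BCD})
\[
\|[\langle\nabla\rangle^{s-1},v\cdot\nabla]\omega\|_{L^2}\les\|\nabla v\|_{L^\infty}\|\omega\|_{H^{s-1}}+\|v\|_{H^s}\|\omega\|_{L^\infty}.\qedhere
\]
\end{proof}

\section{Acoustic energy estimates}\label{s4}

As in \cite{LL,LZ2}, we use the material derivatives $h^{(k)}=D_t^kh$ and $v^{(k)}=D_t^kv$. They satisfy $h^{(k)}=0$ on $\Gamma$ and $v^{(k)}_3=0$ on the bottom.

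Let $Y=(\nabla v,\nabla h)$ and $Z=(\dive v,\nabla h)$. Denote by $\cQ_n$ and $\cR_n$, respectively, the finite sums of products
\[
f(h)\,\pa^{\alpha_1}Y\cdots\pa^{\alpha_l}Y\quad\Bigl(\sum|\alpha_i|\le n\Bigr),\qquad
f(h)\,D_t^{k_1}Y\cdots D_t^{k_l}Y\quad\Bigl(\sum k_i\le n\Bigr),
\]
with $l\ge2$ and $f$ smooth. Both classes are zero for $n<0$. By \eqref{E} we have, schematically, $D_tY=f(h)\pa Z+\cQ_0$. Hence $\pa$ and $D_t$ map $\cQ_n$ to $\cQ_{n+1}$, and by induction
\[
D_t^kY=f(h)\pa^kZ+\cQ_{k-1},\qquad (v^{(k)},h^{(k)})=f(h)\pa^{k-1}Z+\cQ_{k-2},\qquad k\ge1 .
\]
In particular $\cR_n\subset\cQ_n$. Since $Y$ is bounded, the Gagliardo--Nirenberg inequalities give $\|\cQ_n\|_j\les1+\|Y\|_{n+j}$ and
\begin{equation}\label{moser}
\|\cR_n\|_0\les1+\|Z\|_n+\|Y\|_{n-1},\qquad
\|(v^{(k)},h^{(k)})\|_j\les1+\|Z\|_{j+k-1}+\|Y\|_{j+k-2},
\end{equation}
for integers $n,k\ge1$ and $j\ge0$ with $j+k\ge2$. Commuting $D_t^k$ with \eqref{E}, we get
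\begin{equation}\label{sys}
v^{(k+1)}+\nabla h^{(k)}\in\cR_{k-1},\qquad h^{(k+1)}+c^2\dive v^{(k)}\in\cR_{k-1},
\end{equation}
and therefore
\begin{equation}\label{wave}
h^{(k+2)}-c^2\Delta h^{(k)}\in\cR_k+c^2\dive\cR_{k-1}\subset\cQ_k .
\end{equation}

\begin{Lemma}\label{Lac}
We have $\|h\|_3+\|\dive v\|_2\les1$ on $[0,T]$. Moreover, for some $\vartheta<1$,
\begin{equation}\label{ac}
\|h(t)\|_m+\|\dive v(t)\|_{m-1}\les E(0)+\int_0^tE+E(t)^\vartheta .
\end{equation}
\end{Lemma}

\begin{proof}
Let $W^2=\int_\Omega(|v^{(m)}|^2+c^{-2}|h^{(m)}|^2)$. The energy identity for \eqref{sys} with $k=m$ has no boundary term, so \eqref{moser} gives
\begin{equation}\label{W}
W(t)\les W(0)+\int_0^t\bigl(1+\|Z\|_{m-1}+\|Y\|_{m-2}\bigr).
\end{equation}
Put $R=1+\|Y\|_{m-2}$. By \eqref{sys}, $\|h^{(m)}\|_0+\|h^{(m-1)}\|_1\les W+R$. For $0\le k\le m-2$ we apply \eqref{dir} to $h^{(k)}$. We use \eqref{wave} and the fact that, by \eqref{sys}, $\pa_3h^{(k)}$ agrees on the bottom with an element of $\cR_{k-1}$. The result is
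\[
\|h^{(k)}\|_{m-k}\les\|h^{(k+2)}\|_{m-k-2}+R+R_k,\qquad R_k=\mathbf 1_{m-k\ge4}\,|\psi|_{m-k-1/2}\|h^{(k)}\|_{s_0}.
\]
Since $\dive v=-c^{-2}h^{(1)}$, descending induction on $k$ yields
\begin{equation}\label{coer}
\|Z\|_{m-1}\les W+R+\sum_kR_k .
\end{equation}
If $m=3$, then $R\les1$ and $R_k=0$. The first assertion, and with it \eqref{ac} for $m=3$, follows from \eqref{W}, \eqref{coer}, and Gronwall's inequality.

Let $m\ge4$ and $L=E^{1/(m-3)}$. Interpolation between the bounds already known and $E$ gives
\[
|\psi|_r\les L^{(r-s_0)_+},\qquad \|Y\|_r\les L^{(r-3/2)_+},\qquad \|Z\|_r\les L^{(r-2)_+},
\]
for $r\le m-1/2$, $r\le m-3/2$, and $r\le m-1$, respectively. By \eqref{moser}, $\|h^{(k)}\|_{s_0}\les L^{(s_0+k-3)_+}$ for $k\le m-4$. Hence $R+\sum R_k\les L^{m-3-\delta}$, and \eqref{ac} follows.
\end{proof}

From now on we may use that $\nabla h$ and $a$ are bounded in $C^{1/2}$, and that $\|h^{(k)}\|_{3-k}\les1$ for $k\le3$.

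\section{The improved regularity of the Taylor coefficient}\label{s5}

We write $L^qL^p$ for $L^q_tL^p(\TT^2)$.

\begin{Lemma}\label{Ltaylor}
On $[0,T]\times\TT^2$ we have $Da=r+\sum_{j\ge0}Dg_j$, where $\|r\|_{L^1L^\infty}\les1$ and
\begin{align}
\|D^ig_j\|_{L^2L^p}&\les2^{j(i-1-2/p)},&&i=0,1,2,\quad2\le p\le\infty,\label{g1}\\
\|\bp^lD^ig_j\|_{L^\infty L^\infty}&\les2^{j(i+l-1/2)},&&i,l=0,1.\label{g2}
\end{align}
\end{Lemma}

\begin{proof}
Let $f=-\pa_3h^{(1)}|_\Gamma$. Then $Da-f=\pa_3v\cdot\nabla h$ is bounded, and $|f|_{1/2}\les1$.

\emph{Hidden regularity.} Let $q=h^{(2)}$, so that $\|q\|_1+\|D_tq\|_0\les1$. By \eqref{wave}, $D_t^2q-c^2\Delta q$ is bounded in $L^2(\Omega)$. Indeed, $\cR_2$ is covered by \eqref{moser}, and $\dive\cR_1$ by the bounds of $\nabla Y$ in $L^3$ and of $D_tY$ in $H^1\subset L^6$. Multiply by $c^{-2}\chi(x_3)\pa_3q$, where $\chi$ vanishes near the bottom and equals one near $\Gamma$, and integrate by parts. On $\Gamma$ we have $D_tq=0$, and $\nabla q$ is normal. Thus
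\[
\frac12\int_{\TT^2}|\nabla q|^2\big|_\Gamma\,dx'=\frac{d}{dt}\int_\Omega c^{-2}\chi\,D_tq\,\pa_3q+O(1).
\]
Since $Df=-\pa_3q+\pa_3v\cdot\nabla h^{(1)}$ on $\Gamma$, we conclude that $\|Df\|_{L^2L^2}\les1$.

\emph{Construction of $g_j$.} Let $\nu=2^j$. Choose $\chi_j\in C_c^\infty(0,T)$ with $0\le\chi_j\le1$, equal to one outside a set of measure $O(\nu^{-3/4})$, and with $\|\chi_j'\|_{L^2}\les\nu^{3/8}$. By Bernstein's inequality and \eqref{ker}, the function $f_j=\chi_jP_jf$ satisfies
\begin{equation}\label{fj}
\|P_jf-f_j\|_{L^1L^\infty}\les\nu^{-1/4},\qquad\|Df_j\|_{L^2L^p}\les\nu^{1-2/p},\qquad\|\bp^lf_j\|_{L^\infty L^\infty}\les\nu^{l+1/2}.
\end{equation}
Outside $[0,T]$ we set $D=\pt$, and we freeze all other coefficients at their values at $t=0$ or $t=T$. Let $e^{\tau D}$ be the composition with the flow of $D$ on $\RR\times\TT^2$. This flow is bi-Lipschitz in $x'$, uniformly in $\tau$. Fix an even $\varphi\in C_c^\infty(-1,1)$ equal to one near zero. For a small constant $\kappa>0$ put
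\[
\Theta=\varphi\Bigl(\frac{D}{i\kappa\nu}\Bigr)=\frac1{2\pi}\int\hat\varphi(\tau)\,e^{\tau D/(\kappa\nu)}\,d\tau,\qquad g_j=D^{-1}(1-\Theta)f_j .
\]
Along each trajectory these are Fourier multipliers in time. The symbols $(1-\varphi(\tau))/\tau$ and $(1-\varphi(\tau))/\tau^2$ have integrable kernels, so \eqref{g1} and \eqref{g2} follow from \eqref{fj}. We are left with
\[
r=(Da-f)+\sum_j(P_jf-f_j)+\sum_j\Theta f_j .
\]

By Duhamel's formula, the commutator of $\Theta$ with an operator $B$ is $\nu^{-1}$ times an integral, against a finite measure, of operators $e^{\tau D}[D,B]e^{\tau'D}$. In particular $[\Theta,P_j^+]=O(\nu^{-1})$ on $L^2L^p$. Since $f_j=P_j^+f_j$, this gives $\|\Theta f_j\|_{L^2L^\infty}\les\nu\|\Theta f_j\|_{L^2L^2}+\nu^{-1/2}$. It therefore suffices to prove, for $j\ge4$, that
\begin{equation}\label{ell}
\|\Theta f_j\|_{L^2L^2}\les\nu^{-1/2-\alpha},\qquad\alpha=\frac{1+\delta}2\in\Bigl(\frac12,\frac58\Bigr].
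\end{equation}

\emph{The elliptic region.} Let $\|\cdot\|$ be the norm of $L^2(\RR\times\cS)$. Let $Q=\Theta\chi_j\chi(z)P_j$, where now $\chi=1$ near $z=0$ and $\chi=0$ near $z=-d$. Each of the operators $X\in\{\cD,\nabla_\psi,\tilde c^2\nabla_\psi\}$ is a sum of terms of the form $D$ or $b\pa$, with $\pa\in\{\pa_1,\pa_2,\pa_z\}$. Here $Db$ and $\pa_zb$ are bounded, and $|b|_{3/2+\delta}\les1$ uniformly in $t$ and $z$. For such $b$, and for $b=V$, \eqref{bony} and \eqref{ker} give
\begin{equation}\label{K}
|[P_j,b]F|_0\les\nu^{-\theta-\alpha}|F|_\theta,\qquad0\le\theta\le1 .
\end{equation}
Duhamel's formula gives $\|[\Theta,b\pa]F\|\les\nu^{-1}\|\nabla F\|$, and $[\Theta,D]=0$. The terms in which a derivative falls on a cutoff are covered by $\|\chi_j'\|_{L^2}\les\nu^{1-\alpha}$. Altogether,
\[
\|[Q,X]F\|\les\nu^{1-i-\alpha}\sup_t\|F\|_{H^i(\cS)},\qquad i=1,2 .
\]

Let $y$, $\eta_0$, and $\eta$ be the result of applying $Q$ to the pullbacks of $h^{(1)}$, $h^{(2)}$, and $\nabla h^{(1)}$. For $k=1$ the right side of \eqref{wave} lies in $\cQ_1$, which is bounded in $H^{1/2+\delta}$. Therefore, in the norm $\|\cdot\|$, we have $(\eta_0,\eta)=O(\nu^{-1})$ and
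\begin{equation}\label{first}
(\eta_0,\eta)=(\cD y,\nabla_\psi y)+O(\nu^{-1-\alpha}),\qquad \cD\eta_0-\tilde c^2\nabla_\psi\cdot\eta=O(\nu^{-\alpha}).
\end{equation}
The operators $X$ are skew-adjoint up to bounded terms, and $y$ vanishes on $\pa\cS$. Testing the second equation with $y$, we obtain
\[
\|\tilde c\,\nabla_\psi y\|^2-\|\cD y\|^2\les\nu^{-\alpha}\|y\|+\nu^{-1-\alpha}\bigl(\|\nabla y\|+\|\cD y\|\bigr).
\]
The support of $\varphi$ and the bound for $[\Theta,P_j^+]$ give
\[
\|\cD y\|\le C\kappa\nu\|y\|+Cd\|\nabla y\|,\qquad \nu\|y\|\le C\|\bp y\|+O(\nu^{-2}),
\]
with $C$ independent of $\kappa$ and $d$. We now fix $\kappa$ and $d$ small. Then $\|\nabla y\|+\|\cD y\|\les\nu^{-1-\alpha}$, and so $\|(\eta_0,\eta)\|\les\nu^{-1-\alpha}$.

The derivative $D$ costs a factor $\nu$ on the range of $\Theta$. Commuting $\Theta$ with $\bp$ and with $\bp P_j^+$ gives $\|\bp(\eta_0,\eta)\|\les\nu\|(\eta_0,\eta)\|+\nu^{-1}$. Hence the second equation in \eqref{first} shows that
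\[
\Sigma=\tilde c^2N\cdot\eta-(u-u(0))\cdot N\,\eta_0
\]
satisfies $\|\pa_z\Sigma\|\les\nu^{-\alpha}$. Consequently $\|\Sigma(0)\|_{L^2L^2}^2\le2\|\Sigma\|\|\pa_z\Sigma\|\les\nu^{-1-2\alpha}$. Finally, $\nabla h^{(1)}=-Nf$ on $\Gamma$, so \eqref{K} with $\theta=1/2$ gives
\[
\Sigma(0)=-\gamma N\cdot\Theta\chi_jP_j(Nf)=-\gamma|N|^2\Theta f_j+O(\nu^{-1/2-\alpha})\quad\text{in }L^2L^2 .
\]
This proves \eqref{ell}.
\end{proof}

\section{Energy estimates on the free surface}\label{s6}

Fix a large $k$, let $\lambda=2^k$, and drop the index from $P_k$, $P_k^+$, and $S_k$. The letter $\epsilon=\epsilon_k(t)$ denotes nonnegative quantities with
\[
\sum_k2^{2ks}\epsilon_k(t)^2\les E(t)^2 .
\]
Since $s>1$, a sum $\sum_{j\ge k}2^{j\theta}\epsilon_j$ with $\theta\le1$ is again of the form $\lambda^\theta\epsilon$. For a function on $\cS$ we use the average over the boundary layer
\[
\av F=\int_{-d}^0\lambda(1+\lambda|z|)^{-3}|F(z)|_0\,dz .
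\]
It satisfies
\begin{equation}\label{avg}
\av F\les\sup_z|F|_0,\qquad\av F\les\lambda^{1/2}\|F\|_{L^2(\cS)},\qquad\av{zF}\les\lambda^{-1/2}\|F\|_{L^2(\cS)}.
\end{equation}
In this section $O(\cdot)$ refers to $\av\cdot$ for functions on $\cS$ and to $|\cdot|_0$ for functions on $\TT^2$.

\subsection{Boundary layer operators}
Introduce the symbols
\[
\Lambda=\sqrt{|N|^2|\xi|^2-(\xi\cdot\zeta)^2},\qquad\ell=\frac{\Lambda-i\xi\cdot\zeta}{|N|^2},\qquad n=(n',n_3)=\ell N-(i\xi,0).
\]
A direct computation gives
\begin{equation}\label{alg}
n_3=\Lambda+n'\cdot\zeta,\qquad i\xi\cdot n'=\ell\Lambda .
\end{equation}
Let $\Op(b)$ be the operator on $\TT^2$ with the symbol $b\,\varphi(\xi/\lambda)$, where $\varphi\in C_c^\infty(\RR^2\setminus\{0\})$ is even and equals one for $1/4\le|\xi|\le4$.

Suppose that $b=b_0(\zeta,\xi)e^{z\ell}$, where $z\le0$ and $b_0$ is smooth and homogeneous of degree $\theta$ in $\xi$. Put $M_b=\lambda^\theta e^{c_0\lambda z}$, with $c_0>0$ small. Then $\Op(b)$ has a kernel $\mathsf k(\zeta(x'),x'-y')$ with
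\[
|\pa_\zeta^i\pa_y^l\mathsf k(\zeta,y)|\les M_b\lambda^{2+l}(1+\lambda|y|)^{-10}.
\]
Recall that $\zeta\in C^{1/2}$ and that $D\zeta$ and $\bp V$ are bounded. Schur's test gives, in the operator norm on $L^2$,
\begin{equation}\label{calc}
\begin{gathered}
\|\Op(b)\|+\|[D,\Op(b)]\|\les M_b,\qquad\|[\Op(b),f]\|\les\lambda^{-1/2}M_b\|f\|_{C^{1/2}},\\
\|\Op(b)^*-\Op(\bar b)\|\les\lambda^{-1/2}M_b,\qquad
\|\Op(b)\Op(b_1)-\Op(bb_1)\Op(1)\|\les\lambda^{-1/2}M_bM_{b_1}.
\end{gathered}
\end{equation}
For $b_0$ as above, let
\[
\cP_{b_0}F=\int_{-d}^0\Op(b_0e^{z\ell})F(z)\,dz,\qquad\text{so that}\quad|\cP_{b_0}F|_0\les\lambda^{\theta-1}\av F .
\]

With $H=\tilde h$ and $G=\Op(\Lambda^{1/2})$, we define the good unknowns
\[
w'=Pu'+P(\zeta P^+u_3),\qquad w_3=Pu_3,\qquad q=PH+(Sa)P\psi,
\]
and the real-valued surface variables
\[
\phi=\cP_{n'/\Lambda}\cdot w'+\cP_1w_3,\qquad\Psi=P\psi+\cP_1P\log\tilde\rho .
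\]

\begin{Lemma}\label{Lred}
We have $\phi=O(\lambda^{-1/2}\epsilon)$, $\Psi=P\psi+O(\lambda^{-1/2}\epsilon)$, and
\begin{gather}
D\Psi=G^2\phi+O(\epsilon),\qquad D\phi=-a\Psi+O(\lambda^{-1/2}\epsilon),\label{ww}\\
N\cdot Pu(0)=G^2\phi+\cP_1P(\nabla_\psi\cdot u)+O(\epsilon).\label{nv}
\end{gather}
\end{Lemma}

\begin{proof}
Let $F$ be one of $u$, $H$, $\log\tilde\rho$. By \eqref{comp}, $\|F\|_{H^s(\cS)}\les E$. Thus
\[
\|PF\|_{L^2(\cS)}\les\epsilon,\qquad\|P\pa_zF\|_{L^2(\cS)}\les\lambda\epsilon,\qquad\sup_z|PF|_0\les\lambda^{1/2}\epsilon .
\]
In particular $w=O(\lambda^{1/2}\epsilon)$, which gives the first two assertions.

By \eqref{flat}, $\cD F-DF=zF_1$, where $F_1=\int_0^1(\pa_zu)(\theta z)\,d\theta\cdot\nabla_\psi F$. Both factors of $F_1$ are bounded and have norm $\les E$ in $L^2_zH^{s-1}$. By \eqref{avg}, $zPF_1=O(\lambda^{1/2}\epsilon)$. Applying \eqref{bony} to $V\cdot\bp F$, we also get $[P,D]F=O(\lambda^{1/2}\epsilon)$. Therefore
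\begin{equation}\label{DP}
DPF=P\cD F+O(\lambda^{1/2}\epsilon),
\end{equation}
and the same holds for $P^+$.

\emph{The momentum equation.} Since $\cD u=-(\bp H-\zeta H_z,H_z)$, we get from \eqref{DP} and \eqref{ker} that $Dw_3=-\pa_zq+O(\lambda^{1/2}\epsilon)$ and
\[
Dw'=-\bp PH+P(\zeta H_z)-P(\zeta P^+H_z)+O(\lambda^{1/2}\epsilon).
\]
As $H_z$ is bounded in $C^{1/2}$, \eqref{bony} shows that the two middle terms add up to $(SH_z)P\zeta+O(\lambda^{1/2}\epsilon)$. Moreover, $|SH_z+Sa|\les|z|^{1/2}$ and $|\bp Sa|\les\lambda^{1/2}$. Hence
\[
Dw'=-\bp q+O(\lambda^{1/2}\epsilon).
\]
By \eqref{calc} and the second identity in \eqref{alg},
\[
D\phi=-\int_{-d}^0\pa_z\bigl(\Op(e^{z\ell})q\bigr)\,dz+O(\lambda^{-1/2}\epsilon)=-(Sa)P\psi+O(\lambda^{-1/2}\epsilon).
\]
Here we used $H(0)=0$, $\Op(1)q=q$, and the exponential smallness of the term at $z=-d$. Since $|Sa-a|\les\lambda^{-1/2}$, this is the second equation in \eqref{ww}.

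\emph{The divergence.} We have $\nabla_\psi\cdot u=\bp\cdot u'+N\cdot\pa_zu$. By \eqref{bony}, the boundedness of $\pa_zu$, and $P^+\pa_zu=O(\lambda^{3/2}\epsilon)$,
\[
P(\nabla_\psi\cdot u)=\bp\cdot Pu'+N\cdot\pa_zPu+O(\lambda\epsilon).
\]
Apply $\cP_1$, move $N$ into the symbol by \eqref{calc}, and integrate by parts in $z$. This gives
\[
\cP_1P(\nabla_\psi\cdot u)=N\cdot Pu(0)-\cP_n\cdot Pu+O(\epsilon).
\]
On the other hand, $w'=Pu'+\zeta Pu_3+O(\epsilon)$. By \eqref{calc} and the first identity in \eqref{alg},
\[
G^2\phi=\cP_{n'}\cdot w'+\cP_\Lambda w_3+O(\epsilon)=\cP_n\cdot Pu+O(\epsilon).
\]
This proves \eqref{nv}.

\emph{The kinematic condition.} By \eqref{bony}, $P(V\cdot\zeta)=V\cdot P\zeta+\zeta\cdot PV+O(\epsilon)$, because $V$ is Lipschitz and $\zeta\in C^{1/2}$. So $D\psi=u_3(0)$ gives $DP\psi=N\cdot Pu(0)+O(\epsilon)$. Since $\cD\log\tilde\rho=-\nabla_\psi\cdot u$, \eqref{DP} gives
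\[
D\cP_1P\log\tilde\rho=-\cP_1P(\nabla_\psi\cdot u)+O(\epsilon).
\]
Adding the last two relations and using \eqref{nv}, we obtain the first equation in \eqref{ww}.
\end{proof}

\subsection{The adiabatic energy}
With $r$ as in Lemma~\ref{Ltaylor}, put
\[
J(t)^2=E(0)^2+\int_0^t\bigl(1+\|r\|_{L^\infty}\bigr)E^2 .
\]

\begin{Lemma}\label{Lsurf}
For every $\varepsilon>0$,
\[
|\psi|_s+|N\cdot\bp u(0)|_{s-3/2}\les C_\varepsilon J+\varepsilon E+\|\dive v\|_{s-1}.
\]
\end{Lemma}

\begin{proof}
Let $b=a-\sum_{j>k/2}g_j$ and $\beta=\sum_{j\le k/2}Dg_j$, so that $Db=r+\beta$. By \eqref{g2},
\[
\|a-b\|_{L^\infty}\les\lambda^{-1/4},\qquad\|b\|_{C^{1/2}}\les1,\qquad\|\beta\|_{L^\infty}\les\lambda^{1/4},\qquad\|\beta\|_{C^{1/2}}\les\lambda^{1/2}.
\]
In particular $b\ge1/(2A)$ for $k\ge k_0$, if $k_0$ is large. By \eqref{g1}, the function
\[
\alpha_k(t)=\lambda^{1/2}\|a-b\|_{L^\infty}+\lambda^{-1/2}\|D\beta\|_{L^\infty}
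\]
is bounded in $L^2(0,T)$ uniformly in $k$. Define
\[
\cE_k=\int_{\TT^2}\bigl(b^{1/2}\Psi^2+b^{-1/2}(G\phi)^2\bigr),\qquad I_k=\int_{\TT^2}\varkappa\Psi\phi,\qquad\varkappa=\tfrac12\beta b^{-3/2}.
\]

We differentiate $\cE_k$ using \eqref{ww}, with $a=b+(a-b)$. The leading terms are
\[
2\int b^{1/2}\Psi\,G(G\phi)-2\int b^{-1/2}(G\phi)\,G(b\Psi).
\]
They cancel up to $O(\epsilon^2)$, since $G^*-G$ and $[G,b^{\pm1/2}]$ are bounded by \eqref{calc}. Writing $\mathsf e=(1+\|r\|_{L^\infty})\epsilon^2+\alpha_k|\Psi|_0\,\epsilon$, we get
\[
\frac{d\cE_k}{dt}=\int\varkappa\bigl(b\Psi^2-(G\phi)^2\bigr)+O(\mathsf e).
\]
Next, we have
\[
|D\varkappa|\les\lambda^{1/2}(1+\alpha_k+|r|),\qquad|\varkappa(a-b)|\les1,\qquad G^*(\varkappa\phi)=\varkappa G\phi+O(\epsilon),
\]
the last because $\|\varkappa\|_{C^{1/2}}\les\lambda^{1/2}$. Hence \eqref{ww} gives
\[
\frac{dI_k}{dt}=\int\varkappa\bigl((G\phi)^2-b\Psi^2\bigr)+O(\mathsf e).
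\]
The terms containing $\varkappa$ cancel in the sum, so
\[
\frac d{dt}(\cE_k+I_k)\les\alpha_k^2\cE_k+(1+\|r\|_{L^\infty})\epsilon^2 .
\]
Also $\cE_k\les\epsilon^2$ and $|I_k|\le\frac12\cE_k+C\lambda^{-1/2-2s}E^2$. We apply Gronwall's inequality for each $k$ separately, using that $E$ is nondecreasing, and then sum:
\begin{equation}\label{sumE}
\sum_{k\ge k_0}\lambda^{2s}\cE_k(t)\les J(t)^2+2^{-k_0/2}E(t)^2 .
\end{equation}

It remains to recover the norms. By Lemma~\ref{Lred}, $|P\psi|_0\les\cE_k^{1/2}+\lambda^{-1/2}\epsilon$. By \eqref{bony} and \eqref{ker}, $P(N\cdot\bp u(0))=\bp P^+(N\cdot Pu(0))+O(\lambda\epsilon)$. Thus \eqref{nv} gives
\[
\lambda^{-3/2}|P(N\cdot\bp u(0))|_0\les\cE_k^{1/2}+\lambda^{-1}\|P(\nabla_\psi\cdot u)\|_{L^2(\cS)}+\lambda^{-1/2}\epsilon .
\]
By \eqref{comp} and \eqref{int}, $\|\nabla_\psi\cdot u\|_{H^{s-1}(\cS)}\les\|\dive v\|_{s-1}+|\psi|_s$. The frequencies $k<k_0$ contribute at most $C(k_0)\le C(k_0)J$. The lemma follows from \eqref{sumE} with $k_0$ large.
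\end{proof}

\section{Concluding the proofs of Proposition~\ref{P} and Theorem~\ref{T1}}\label{s7}

Insert Lemmas~\ref{Lcurl}, \ref{Lac}, and~\ref{Lsurf} in the Hodge estimate \eqref{hodge}. This gives $E\les C_\varepsilon J+\varepsilon E+E^\vartheta$, and hence $E\les J$. Since $r\in L^1L^\infty$, Gronwall's inequality proves Proposition~\ref{P}.

For Theorem~\ref{T1}, fix $s_0\in(5/2,s)$ and suppose that \eqref{A} holds on $[0,t]$. Proposition~\ref{P} gives $E_{s,3}\le C(A)M$ there. Pull the solution back to $\TT^2\times(0,1)$ by $(x',y)\mapsto(x',y\psi)$. This is an $H^s$ diffeomorphism with $s>5/2$, so it preserves the Sobolev spaces of order at most $s$. The time derivatives of $\psi$ and of the pullbacks of $v$ and $h$ are bounded by $C(A)$. By interpolation, these functions differ from their initial values by at most $C(A,M)t^{1-s_0/s}$ in $H^{s_0}\subset C^1$.

Therefore, if $t\le T(A,M)$, the left side of \eqref{A} is bounded by a constant $C_1(M)$ which does not depend on $A$. We take $A=2C_1(M)$ and conclude by a continuity argument. Finally, Proposition~\ref{P} bounds $E_{m,m}$ for every $m$. A smooth solution on $[0,T')$ with $T'\le T$ thus extends smoothly to $t=T'$, and the local existence theorem continues it further.\qed

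\section{Solutions with $H^3$ data}\label{s8}

\subsection{Correction of the data}\label{corr}
The following device is classical (cf.~\cite{RM}). Up to terms with derivatives of order less than $k$, the expression $\cC_k$ equals $c^k\Delta^{k/2}h$ for even $k$, and $-c^{k+1}\Delta^{(k-1)/2}\dive v$ for odd $k$. Let $y=x_3-\psi$, and add a function of the form $b_k(x')y^k+O(y^{k+1})$ to $h$ if $k$ is even, or to $v_3$ if $k$ is odd. Then $\cC_j|_\Gamma$ is unchanged for $j<k$, while $\cC_k|_\Gamma$ changes by $b_k$ times a nowhere vanishing smooth function of $(h,\zeta)$. The conditions on $\Gamma$ can thus be enforced one after another. The same is true on the bottom, with the parities exchanged.

In particular, \emph{smooth data which are compatible up to order $m-1$ can be made compatible by a perturbation which is arbitrarily small in $H^m$.} Indeed, we use the corrections $b_ky^k\chi(y/d_k)$ for $k\ge m$, where $\chi$ is a cutoff. They tend to zero in $H^m\cap C^{k-1}$ as $d_k\to0$, so their sum is smooth and small if $d_k$ decreases fast enough.

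\subsection{Proof of Corollary~\ref{C1}}
\emph{Existence.} Mollify $\psi$ and the pullbacks of $v$ and $h$ to $\TT^2\times(0,1)$. For $k\le2$, the defect in the $k$-th compatibility condition tends to zero in $H^{5/2-k}(\TT^2)$. We remove these defects successively with a right inverse of the trace operator, and then enforce the remaining conditions as above. This produces smooth compatible data which converge in $H^3$.

By Theorem~\ref{T1}, the corresponding solutions are bounded in $L^\infty H^3$ on a common interval. After the pullback, a subsequence converges in $C_tH^s$ for every $s<3$, and the limit is a solution. Summing \eqref{g1} over $j$ and using weak lower semicontinuity, we find that it satisfies
\begin{equation}\label{yud}
\|Da\|_{L^1(I;L^p)}\les1+p|I|^{1/2},\qquad2\le p<\infty,
\end{equation}
for every interval $I\subset[0,T]$.

\emph{Uniqueness.} Let $(\hat v,\hat h,\hat\psi)$ be another solution with the same data, and put $w=v-\hat v$, $q=h-\hat h$, $\eta=\psi-\hat\psi$. As in \cite{IPTT,LZ2}, we work on the intersection $\Omega_*$ of the two domains. Let $\Gamma_*$ be its upper boundary and $N_*$ the corresponding vector $N$. Set
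\[
X^2=\int_{\Omega_*}\bigl(|w|^2+c^{-2}q^2\bigr)+\int_{\TT^2}a\eta^2 .
\]
Interpolation with $H^3$ gives $\|\nabla q\|_{L^\infty}+\|\bp\eta\|_{L^\infty}+\|\eta\|_{L^\infty}^{1/2}\les X^{1/6}$ and $\|w\|_{L^2(\Gamma_*)}\les X^{5/6}$. Since $\nabla h,\nabla\hat h\in C^{1/2}$, the boundary conditions imply that almost everywhere on $\Gamma_*$
\[
|q-a\eta|\les X^{1/6}|\eta|,\qquad|D\eta-w\cdot N_*|\les|\eta|+X^{1/6}|w| .
\]
The flux $-2\int q\,w\cdot N_*$ in the interior energy identity therefore cancels $2\int a\eta D\eta$ up to $O(X^2)$. The normal velocity of $\Gamma_*$ differs from that of $v$ by $O(|w|)$. This contributes $\int_{\Gamma_*}(|w|+|q|)^3\les X^2$, because $w$ and $q$ are Lipschitz. Hence, uniformly in $p\ge2$,
\[
\frac{d}{dt}X^2\les X^2+\int|Da|\eta^2\les\bigl(1+\|Da\|_{L^p}\bigr)X^{2-2/p}.
\]
We conclude as in \cite{Y}. By \eqref{yud}, $X(t)^{2/p}\le C(t^{1/2}+1/p)$. Letting $p\to\infty$ gives $X=0$ for $t\le(2C)^{-2}$, and we iterate.\qed

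\section{The case $\sigma<3$}\label{s9}

We now prove Theorem~\ref{T2}. In this section $\mu\to\infty$, and implicit constants may depend on everything except $\mu$. An exponent $\theta+$ stands for $\theta+\epsilon$ with arbitrary $\epsilon>0$. The norms $C^j$ and the derivatives $\pa^j$ refer to space and time. We write $U=(v,h)$.

\subsection{The base solution}
Let $h_0\ge-1/2$ be a smooth even function on $\RR$ which is constant near infinity, positive on $(-1,1)$, and equal to $1-x_3$ on $[1/2,5/4]$. Let $U^\circ$ solve the one-dimensional Euler equations on the line with the data $(0,h_0)$. By symmetry, $v_3^\circ=0$ at $x_3=0$. By the finite speed of propagation, there is a small $T_0\le1$ such that
\[
v^\circ=te_3,\qquad h^\circ=-z\qquad\text{for }t\le T_0,\ |z|\le1/8,
\]
where from now on $z=x_3-\psi^\circ$ and $\psi^\circ=1+t^2/2$. Thus $(U^\circ,\psi^\circ)$ solves \eqref{E} with $a=1$.

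We work in the accelerated frame, that is, we use the coordinates $(t,x',z)$ and subtract $te_3$ from the velocity. The momentum equation becomes $D_tv+\nabla h+e_3=0$, and $U^\circ=(0,-z)$ near the surface.

\subsection{From approximate to exact solutions}
Let $\cO=\{0\le t\le T_0,\ x_3\ge0,\ z\le\mu^{-2}\}$. Consider a family $\bar U\in C^\infty(\cO)$ which solves \eqref{E} exactly near the bottom and satisfies $\|\bar U-U^\circ\|_{C^1}\to0$. Assume that $\bar h$ vanishes on a graph $\bar\Gamma=\{x_3=\bar\psi\}$ with $\bar\psi-\psi^\circ=o(\mu^{-2})$. With $\bar D_t=\pt+\bar v\cdot\nabla$, define the residuals
\[
F=\bar D_t\bar v+\nabla\bar h+e_3,\qquad G=\bar D_t\bar h+c^2(\bar h)\dive\bar v,\qquad R=\bar D_t\bar h|_{\bar\Gamma}.
\]
The Sobolev norms of $\bar U$, $F$, and $G$ are taken on the time slices of $\cO$.

\begin{Lemma}\label{Lshadow}
Let $L\in\{\mu,\mu^2\}$, $5/2<s_0<3$, and $\alpha>s_0$, with $L^{1-\alpha}\le\mu^{-3}$. Assume that
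\begin{enumerate}
\item[(a)] $\|\bar h\|_{C^2}\les1$, and $\|\bar U\|_{C^{j+1}}\les L^j$ for all $j\ge0$;
\item[(b)] $\sup_t(\|\bar U\|_{s_0}+|\bar\psi|_{s_0})+\|\bar h(0)\|_3+\|\dive\bar v(0)\|_2\les1$;
\item[(c)] $\sup_t(\|F\|_0+\|G\|_0+|R|_0)\les L^{-\alpha}$.
\end{enumerate}
Given $n\ge3$ and $\epsilon>0$, for large $\mu$ there is a smooth solution $(U,\psi)$ on $[0,T_0]$, with domain in $\cO$, such that $\psi(0)=\bar\psi(0)$, $\|U(0)-\bar U(0)\|_3\to0$, and
\begin{equation}\label{shadow}
\sup_t\bigl(\|U-\bar U\|_r+|\psi-\bar\psi|_r\bigr)\les L^{r-\alpha+\epsilon},\qquad0\le r\le n .
\end{equation}
If $\bar U(0)$ is compatible, we may take $U(0)=\bar U(0)$ for all $n$ and $\epsilon$.
\end{Lemma}

\begin{proof}
Let $m$ be a large integer. By (a), $\|\bar\psi\|_{C^{j+1}}\les L^j$. Interpolating between (a) and (c), we see that the $j$-th derivatives of $F,G,R$ are $O(L^{j-\alpha+})$ in $L^\infty_tL^2$. The traces of those of $F$ and $G$ on $\bar\Gamma$ are $O(L^{j+1/2-\alpha+})$.

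\emph{The data.} Let $\kappa=R/\pa_3\bar h|_{\bar\Gamma}$. The field $\bar D_t-\kappa\pa_3$ is tangent to $\bar\Gamma$, so $(\bar D_t-\kappa\pa_3)^k\bar h=0$ there. This expression differs from $\cC_k[\bar U]$ by a sum of products. Each product contains one of $F,G,\kappa$, and at most $k-1$ derivatives fall in total on the bounded factors $F,G,\kappa,\bar U,\pa\bar U$. Hence, at $t=0$,
\begin{equation}\label{defect}
|\cC_k|_j\les L^{j+k-1/2-\alpha+}.
\end{equation}
We remove these defects for $k=1,\dots,m-1$ as in Section~\ref{corr}, with the corrections $b_ky^k\chi(Ly)$. Each correction is $O(L^{j-1-\alpha+})$ in $H^j$ for every $j$. It is therefore $o(L^j)$ in $C^{j+1}$, and it preserves \eqref{defect} for the later indices. The conditions with $k\ge m$ are enforced by a perturbation which is negligible in $H^m$. The resulting data satisfy $\|U(0)-\bar U(0)\|_j\les L^{j-1-\alpha+}$ for $j\le m$.

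\emph{Stability.} Consider the smooth solution with these data as long as
\begin{equation}\label{boot}
\|U-\bar U\|_{s_0}+|\psi-\bar\psi|_{s_0}+\mu^2\|\psi-\bar\psi\|_{L^\infty}\le c_1,
\end{equation}
where $c_1$ is a small constant. Then \eqref{A} holds uniformly in $\mu$, and Proposition~\ref{P} gives $E_{m,m}\les L^m$. The differences $w=v-\bar v$ and $q=h-\bar h$ satisfy, in $\Omega(t)$,
\[
D_tw+\nabla q=-F+O(|w|),\qquad D_tq+c^2\dive w=-G+O(|w|+|q|).
\]
On $\Gamma$ we have $q=-\bar h$, so $|q|$ is comparable to $|\psi-\bar\psi|$. With $\bar a=-\pa_3\bar h|_\Gamma$, the kinematic condition gives
\[
(\pt+\bar v'|_\Gamma\cdot\bp)(q|_\Gamma)=\bar a\,w\cdot N-\bar D_t\bar h|_\Gamma .
\]
By (a), $\bar a$ is uniformly Lipschitz, and $|\bar D_t\bar h|\les|R|+|q|$ on $\Gamma$. Let
\[
X^2=\int_\Omega\bigl(|w|^2+c^{-2}q^2\bigr)+\int_{\TT^2}\frac{(q|_\Gamma)^2}{\bar a}.
\]
The boundary terms $q\,w\cdot N$ cancel in its derivative, and $(X^2)'\les X^2+L^{-\alpha}X$. Thus $X\les L^{-\alpha}$. Interpolation with $E_{m,m}\les L^m$ gives \eqref{shadow} if $m$ is large. For small $\epsilon$, this shows that the left side of \eqref{boot} tends to zero. By continuity, Proposition~\ref{P}, and the local existence theorem, the solution extends to $[0,T_0]$.
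\end{proof}

\subsection{The focused sound wave}
Fix $T\in(0,T_0]$, a nonzero function $0\le\chi\in C_c^\infty(0,T)$, and a large constant $M$. Let $c_\circ=c(-z)$. Choose $\eta_0\le1/4$ with $\eta_0c_\circ\le1/2$ for $|z|\le1/8$. For $|\eta|\le\eta_0$ put $S(z,\eta)=\int_0^z(c_\circ^{-2}-|\eta|^2)^{1/2}$ and
\[
\varphi_\eta=e^{2i\mu(t+\eta\cdot x')}\bigl(b_+e^{2i\mu S}-b_-e^{-2i\mu S}\bigr).
\]
The amplitudes $b_\pm(t,z)$ solve the transport equations
\[
2\pt b_\pm\mp2c_\circ^2S_z\pa_zb_\pm\pm(S_z-c_\circ^2S_{zz})b_\pm=0,\qquad b_\pm|_{z=0}=\Bigl(1\pm\frac{iS_z(0,\eta)}{2\mu}\Bigr)\chi(t).
\]
We take $T_0$ so small that, for $0\le t\le T_0$, they are supported in $|z|<1/8$. At $t=0$ they vanish near $z=0$. By construction,
\[
(\pt^2+\pa_z-c_\circ^2\Delta)\varphi_\eta=O(1),\qquad(\pt^2+\pa_z)\varphi_\eta|_{z=0}=O(1),\qquad\pt\varphi_\eta|_{z=0}=O(1).
\]
Let $\operatorname{avg}$ be the average over the points $\eta\in\pi\mu^{-1}\mathbb Z^2$ with $|\eta|\le\eta_0$. Their number is comparable to $\mu^2$. Set
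\[
\varphi=M\mu^{-3}\operatorname{Im}\operatorname{avg}\frac{\varphi_\eta}{S_z(0,\eta)},\qquad U^1=U^\circ+(\nabla\varphi,-\pt\varphi).
\]
By orthogonality in $x'$, the average gains a factor $\mu^{-1}$ in $L^2(\TT^2)$. Thus
\[
\|\pa^j\varphi\|_{L^\infty}\les\mu^{j-3},\qquad\sup_{t,z}|\pa^j\varphi|_0\les\mu^{j-4}.
\]
On $z=0$, the function $\pt\varphi$ is $O(\mu^{-3})$ in $L^\infty$ and $O(\mu^{-4})$ in $L^2$. The same bounds hold for the displacement of the surface $\{h^1=0\}$, which is then $O(\mu^{r-4+})$ in $H^r$ by interpolation.

The linear parts of the residuals $G$ and $R$ of $U^1$ are $-(\pt^2+\pa_z-c_\circ^2\Delta)\varphi$ and $-(\pt^2+\pa_z)\varphi|_{z=0}$, while $F$ has no linear part. These are $O(\mu^{-4})$ in $L^2$. So are the quadratic terms and the error made by evaluating $R$ at $z=0$. The data $U^1(0)$ are compatible, as they agree with $U^\circ(0)$ near the boundary. Hence Lemma~\ref{Lshadow} applies with $L=\mu$ and $\alpha=4$.

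Let $(U^*,\psi^*)$ be the resulting solution, and let $\beta=\psi^*-\psi^\circ$. By \eqref{shadow} and the Sobolev embedding,
\begin{equation}\label{star}
|\beta|_r\les\mu^{r-4+},\qquad\|\pa^j\beta\|_{L^\infty}\les\mu^{j-3+},\qquad\|\pa^j(U^*-U^1)\|_{L^\infty}\les\mu^{j-5/2+}.
\end{equation}
For time derivatives we used interpolation with the bounds $\|(U^*,\psi^*)\|_{C^{j+1}}\les\mu^j$, which follow from the equations.

Extend $U^*-U^1$ to $\cO$ by Stein's operator in space and time, which preserves \eqref{star}. The added strip has thickness $O(\mu^{-2})$, so $\|U^*-U^1\|_3\to0$ on the slices of $\cO$. The residuals $F$ and $G$ of $U^*$ vanish to infinite order on $\Gamma^*=\{z=\beta\}$, and their $j$-th derivatives are $O(\mu^j)$. By Taylor's formula they are smaller than any power of $\mu^{-1}$ in the strip.

Let $y=\mu x'$ and $B(t,y)=2M\chi(t)\operatorname{avg}\cos(2\eta\cdot y)$. All derivatives of $B$ are bounded, and
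\begin{equation}\label{B}
B(t,y)\ge M\chi(t)\qquad\text{for }|y|\le2 .
\end{equation}
Since $\pt\pa_z\varphi_\eta=-8\mu^2S_z\chi e^{2i\mu(t+\eta\cdot x')}+O(\mu)$ at $z=0$, we infer from \eqref{star} that on $\Gamma^*$, with $D^*=\pt+v^*\cdot\nabla$,
\begin{equation}\label{bg}
\begin{gathered}
-\pa_zh^*=1-4\mu^{-1}B\sin2\mu t+O(\mu^{-3/2+}),\qquad\pa_zD^*h^*=8B\cos2\mu t+O(\mu^{-1/2+}),\\
\bp h^*=O(\mu^{-2+}),\qquad\pa^jV^*=O(\mu^{j-5/2+}).
\end{gathered}
\end{equation}
For $z\ge-1/8$ we also have $\pa^j(U^*-U^\circ)=O(\mu^{j-2})$.

\subsection{The resonant surface wave}
Fix a nonzero function $0\le A_0\in C_c^\infty(\{|y|<1\})$, and solve
\begin{equation}\label{env}
\pt A_\pm\mp\tfrac12\pa_{y_1}A_\pm=BA_\mp,\qquad A_\pm(0)=A_0 .
\end{equation}
The functions $A_\pm$ are supported in $|y|\le2$ and have bounded derivatives. By \eqref{B} they are nonnegative, and
\begin{equation}\label{growth}
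\int(A_++A_-)(T,y)\,dy\ge2\exp\Bigl(M\int\chi\Bigr)\int A_0 .
\end{equation}
Let $\lambda=\mu^2$ and
\[
g(t,x')=\sum_\pm A_\pm e^{\pm i\mu t}\Bigl(1\pm\frac{3i}{4\mu}Be^{\pm2i\mu t}\Bigr)\Big|_{y=\mu x'} .
\]
Then
\begin{equation}\label{mathieu}
g_{tt}+8B\cos(2\mu t)\,g_t+\bigl(1-4\mu^{-1}B\sin2\mu t\bigr)(\lambda g-i\pa_1g)=O(1).
\end{equation}
Indeed, the terms of order $\mu$ containing $e^{\pm i\mu t}$ cancel by \eqref{env}, and those containing $e^{\pm3i\mu t}$ cancel by the choice of the corrector.

Let $\theta\in(0,1)$, and let $\chi_0(z)$ be a cutoff supported in $|z|<1/8$ and equal to one near zero. Define
\[
f=e^{-\lambda\beta}g,\qquad\cF=f-iz\pa_1f-\frac{z^2}2\pa_1^2f-\frac z{2\lambda}\pa_2^2f,\qquad
\phi=\theta\mu^{-2s}\chi_0\operatorname{Re}\bigl(e^{\lambda(ix_1+z)}\cF\bigr),
\]
and
\[
\bar U=U^*+(w,q),\qquad w=\nabla\phi,\qquad q=-D^*\phi .
\]
Put $\varpi=\mu^{-2s}e^{\lambda z/2}\mathbf 1_{|x'|\le2/\mu}$, so that $\|\varpi\|_0\les\mu^{-2s-2}$. By \eqref{star}, $\pa^jf=O(\mu^j)$. Hence $\pt^i\nabla^j\phi=O(\mu^{i+2j}\varpi)$ on $\cO$. We use $2s>5$ repeatedly below.

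\emph{Interior residuals.} The choice of $\cF$ gives $2\lambda(i\pa_1+\pa_z)\cF+\Delta\cF=O(\mu(1+\lambda|z|)^2)$. Thus $\nabla^j\Delta\phi=O(\mu^{1+2j}\varpi)$. Moreover,
\[
D^*q=\mu^2\phi+O(\mu^{1+}\varpi),\qquad w\cdot\nabla h^*=-\lambda\phi+O(\mu\varpi),
\]
and the leading terms cancel since $\lambda=\mu^2$. Up to the negligible residuals of $U^*$,
\begin{align*}
F&=[D^*,\nabla]\phi+w\cdot\nabla v^*+w\cdot\nabla w,\\
G&=D^*q+w\cdot\nabla h^*+w\cdot\nabla q+c^2(\bar h)\Delta\phi+(\gamma-1)q\dive v^* .
\end{align*}
Both are $O(\mu^{1+}\varpi)$, and so $\|F\|_0+\|G\|_0\les\mu^{-2s-1+}$.

\emph{Boundary residual.} The zero set of $\bar h$ near $z=0$ is a graph with
\begin{equation}\label{elev}
\bar\psi-\psi^*=\bigl(1+O(\mu^{-1})\bigr)\,q|_{\Gamma^*}=O(\mu^{1-2s}).
\end{equation}
We have $\bar D_t\bar h=D^*h^*+D^*q+w\cdot\nabla h^*+w\cdot\nabla q$, and $D^*h^*=0$ on $\Gamma^*$. Expanding around $\Gamma^*$ and using \eqref{bg}, we get
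\[
-R=\Bigl((D^*)^2\phi+8B\cos(2\mu t)D^*\phi+\bigl(1-4\mu^{-1}B\sin2\mu t\bigr)\pa_z\phi\Bigr)\Big|_{\Gamma^*}+O(\mu^{1/2-2s+}).
\]
By \eqref{star}, on $\Gamma^*$ we have
\[
\pa^j(e^{\lambda\beta}\cF|_{z=\beta}-g)=O(\mu^{j-2+}),\qquad\pa_z(e^{\lambda z}\cF)=\lambda g-i\pa_1g+O(\mu^{0+}).
\]
The field $D^*$ acts on $\Gamma^*$ as $\pt+V^*\cdot\bp$. Hence, by \eqref{bg},
\begin{equation}\label{Dphi}
(D^*)^j\phi|_{\Gamma^*}=\theta\mu^{-2s}\Bigl(\operatorname{Re}(e^{i\lambda x_1}\pt^jg)+O(\mu^{j-3/2+})\Bigr),\qquad j=1,2 .
\end{equation}
Now \eqref{mathieu} gives $R=O(\mu^{1/2-2s+})$. As $R$ is supported in $|x'|\le2/\mu$, we obtain $|R|_0\les\mu^{-2s-1/2+}$.

\emph{Size of the perturbation.} The bounds for $\phi$ and \eqref{elev} give
\begin{equation}\label{size}
\|w\|_s\les1,\qquad\|w\|_{C^1}+\|q\|_{C^2}+\|q\|_3+\|\dive w\|_2\les\mu^{5-2s},\qquad|\bar\psi-\psi^*|_0\les\lambda^{-s}.
\end{equation}
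By interpolation, $|\bar\psi-\psi^*|_{s_0}\to0$ for $s_0\in(5/2,s)$. Hence Lemma~\ref{Lshadow} applies with $L=\lambda$ and $\alpha=s+1/8$. It provides smooth solutions $(U,\psi)$ on $[0,T_0]$ with
\begin{equation}\label{close}
\sup_t|\psi-\bar\psi|_0=o(\lambda^{-s}).
\end{equation}
They converge to the base solution uniformly, together with their first spatial derivatives. Thus $K\le K^\circ$ for large $\mu$, where $K^\circ$ depends only on the base solution.

\subsection{Concluding the proof of Theorem~\ref{T2}}
Below, $c_0$ and $C_0$ are positive constants independent of $\mu$, $\theta$, and $M$.

At $t=0$ we have $\beta=B=0$ and $f=2A_0(\mu x')$, so $\|w(0)\|_s\le C_0\theta$. Since $A_+(0)=A_-(0)$, we have $g_t(0)=O(1)$. By \eqref{elev} and \eqref{Dphi}, $|\bar\psi(0)-\psi^\circ(0)|_0\les\mu^{-1}\lambda^{-s}$, and interpolation shows that the $H^s$ norm of this difference tends to zero. The sound wave has $H^\sigma$ norm $O(\mu^{\sigma-3})$, which tends to zero because $\sigma<3$. Together with \eqref{size} and Lemma~\ref{Lshadow}, this shows that the distance between the initial data in Theorem~\ref{T2} is at most $C_0\theta+o(1)$.

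Now let $\mu\to\infty$ along $\mu T\in\pi/2+2\pi\mathbb N$. Then $g_t(T)=-\mu(A_++A_-)+O(1)$, so by \eqref{elev} and \eqref{Dphi}
\[
(\bar\psi-\psi^*)(T)=\theta\mu^{1-2s}\Bigl((A_++A_-)(T,\mu x')\cos\lambda x_1+O(\mu^{-1})\Bigr).
\]
We test with $\tau=\mu\chi_1(\mu x')\cos\lambda x_1$, where $\chi_1\in C_c^\infty(\RR^2)$ equals one for $|y|\le2$. Note that $|\tau|_0\le C_0$ and $|\tau|_{-s}\le C_0\lambda^{-s}$. Repeated integration by parts and \eqref{star} give $\int\psi^*(T)\tau=o(\lambda^{-s})$. Using \eqref{close}, we arrive at
\[
\lambda^s\int_{\TT^2}\psi(T)\,\tau=\frac\theta2\int(A_++A_-)(T,y)\,dy+o(1).
\]
By \eqref{growth}, $|\psi(T)|_s\ge c_0\theta\exp(M\int\chi)-o(1)$. It remains to choose $\theta$ small, then $M$ large, and finally $\mu$ large.\qed

\appendix
\section{Products, compositions, and Hodge-type bounds}\label{sA}

We assume \eqref{A}. Let $f=f(x')$, and let $g$ be a function on $\TT^2$, on $\TT^2\times\RR$, or on a half-space. Bony's decomposition in $x'$ gives
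\begin{equation}\label{prod}
\|fg\|_{H^r}\les|f|_{1+\delta}\|g\|_{H^r}+\mathbf 1_{r>1+\delta}\,|f|_r\|g\|_{H^{1+\delta}},\qquad r\ge0 .
\end{equation}
Since $|\psi|_{2+\delta}\les1$, interpolation and Young's inequality give, for $0<\theta<\theta'\le r$,
\begin{equation}\label{int}
|\psi|_{2+\delta+\theta}\|g\|_{r-\theta}\le\varepsilon\|g\|_r+C_\varepsilon|\psi|_{2+\delta+\theta'}\|g\|_{r-\theta'} .
\end{equation}

\begin{Lemma}[Composition]
For $r\ge0$ we have, on $\TT^2\times\RR$,
\begin{equation}\label{comp}
\|\tilde g\|_{H^r}\les\|g\|_{H^r}+\mathbf 1_{r>2+\delta}\,|\psi|_r\|g\|_{H^{2+\delta}},
\end{equation}
and the same holds with $g$ and $\tilde g$ exchanged.
\end{Lemma}

\begin{proof}
For $r\le1$ this holds because the change of variables is bi-Lipschitz. The step from $r-1$ to $r$ follows from the chain rule and \eqref{prod}. When $r>3+\delta$, the induction hypothesis produces the term $|\psi|_{r-1}\|g\|_{H^{3+\delta}}$, which is handled by \eqref{int}. The inverse change of variables has the same form, with $-\psi$ in place of $\psi$.
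\end{proof}

\begin{Lemma}[Hodge-type estimates]
The velocity satisfies
\begin{equation}\label{hodge}
\|v\|_s\les1+\|\dive v\|_{s-1}+\|\curl v\|_{s-1}+|N\cdot\bp u(0)|_{s-3/2}+|\psi|_s .
\end{equation}
If $q=0$ on $\Gamma$ and $j\ge2$ is an integer, then
\begin{equation}\label{dir}
\|q\|_j\les\|\Delta q\|_{j-2}+|\pa_3q(\cdot,0)|_{j-3/2}+\|q\|_1+\mathbf 1_{j\ge4}\,|\psi|_{j-1/2}\|q\|_{s_0}.
\end{equation}
\end{Lemma}

\begin{proof}
We claim that, for a vector field $X$ on $\Omega$ and $r\ge1$,
\[
\|X\|_r\les\|\dive X\|_{r-1}+\|\curl X\|_{r-1}+\|X\|_0+|X_3(\cdot,0)|_{r-1/2}+\mathbf 1_{r>2+\delta}|\psi|_r\|X\|_{2+\delta}+\mathcal B .
\]
Here $\mathcal B$ is either of the quantities
\begin{gather*}
\bigl|N\times X|_\Gamma\bigr|_{r-1/2}+\mathbf 1_{r>3/2+\delta}|\psi|_{r+1/2}\|X\|_{3/2+\delta},\\
\bigl|N\cdot\bp(X|_\Gamma)\bigr|_{r-3/2}+|\psi|_{r-1/2}\|X\|_{s_0}\qquad(r\ge s_0).
\end{gather*}
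For a flat boundary this is the classical estimate with tangential or normal boundary data, and no terms with $\psi$ are needed. After a cutoff in $x_3$ we may therefore assume that $X$ vanishes near the bottom, and pass to $\tilde X$ on $\{z<0\}$.

Take a partition of unity in $x'$ at a small scale $\ell$, with centers $x_i'$, and let $\chi_i$ be cutoffs at the same scale which equal one on the patches. By scaling, the functions $f_i=\chi_i(\zeta-\zeta(x_i'))$ satisfy $|f_i|_{3/2+\delta}\les1$ and $|f_i|_0\les\ell^{3/2+\delta}$. Hence $|f_i|_{1+\delta}\les\ell^{1/2}$. On each patch we apply the classical estimate for the half-space with the slope $\zeta(x_i')$. The errors are lower order terms and products of $f_i$ with the localized field or its first derivatives. By \eqref{prod}, the top order parts of these products are absorbed when $\ell$ is small, and the remaining parts are the stated terms with $\psi$. Returning to $\Omega$ by \eqref{comp} and \eqref{int} proves the claim.

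The second choice of $\mathcal B$, with $X=v$, gives \eqref{hodge}. For \eqref{dir} we use the first choice, with $X=\nabla q$ and $r=j-1$, noting that $N\times\nabla q=0$ on $\Gamma$. If $j=3$, the term $|\psi|_{5/2}\|X\|_{3/2+\delta}$ is absorbed by interpolation. If $j\ge4$, \eqref{int} reduces $|\psi|_r\|X\|_{2+\delta}$ to $|\psi|_{r+1/2}\|X\|_{3/2+\delta}$.
\end{proof}

\begin{thebibliography}{WZZZ}

\bibitem[ABZ]{ABZ} T.~Alazard, N.~Burq, and C.~Zuily, \emph{On the Cauchy problem for gravity water waves}, Invent. Math. 198 (2014).

\bibitem[Al]{Al} S.~Alinhac, \emph{Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels}, Comm. Partial Differential Equations 14 (1989).

\bibitem[BCD]{BCD} H.~Bahouri, J.-Y.~Chemin, and R.~Danchin, \emph{Fourier analysis and nonlinear partial differential equations}, Springer, 2011.

\bibitem[BU]{BU} T.~B.~Benjamin and F.~Ursell, \emph{The stability of the plane free surface of a liquid in vertical periodic motion}, Proc. Roy. Soc. London A 225 (1954).

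\bibitem[CDS]{CDS} F.~Colombini, E.~De Giorgi, and S.~Spagnolo, \emph{Sur les \'equations hyperboliques avec des coefficients qui ne d\'ependent que du temps}, Ann. Scuola Norm. Sup. Pisa 6 (1979).

\bibitem[CDFM]{CDFM} F.~Colombini, D.~Del Santo, F.~Fanelli, and G.~M\'etivier, \emph{A well-posedness result for hyperbolic operators with Zygmund coefficients}, arXiv:1305.1292.

\bibitem[CHS]{CHS} D.~Coutand, J.~Hole, and S.~Shkoller, \emph{Well-posedness of the free-boundary compressible 3-D Euler equations with surface tension and the zero surface tension limit}, SIAM J. Math. Anal. 45 (2013).

\bibitem[GLL]{GLL} D.~Ginsberg, H.~Lindblad, and C.~Luo, \emph{Local well-posedness for the motion of a compressible, self-gravitating liquid with free surface boundary}, Arch. Ration. Mech. Anal. 236 (2020).

\bibitem[IPTT]{IPTT} M.~Ifrim, B.~Pineau, D.~Tataru, and M.~A.~Taylor, \emph{Sharp Hadamard local well-posedness, enhanced uniqueness and pointwise continuation criterion for the incompressible free boundary Euler equations}, arXiv:2309.05625.

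\bibitem[KA]{KA} U.~Kadri and T.~R.~Akylas, \emph{On resonant triad interactions of acoustic-gravity waves}, J. Fluid Mech. 788 (2016).

\bibitem[LLT]{LLT} I.~Lasiecka, J.-L.~Lions, and R.~Triggiani, \emph{Nonhomogeneous boundary value problems for second order hyperbolic operators}, J. Math. Pures Appl. 65 (1986).

\bibitem[Li]{Li} L.~Li, \emph{A regularity result for the free boundary compressible Euler equations of a liquid}, arXiv:2212.06918.

\bibitem[L]{L} H.~Lindblad, \emph{Well posedness for the motion of a compressible liquid with free surface boundary}, Comm. Math. Phys. 260 (2005).

\bibitem[LL]{LL} H.~Lindblad and C.~Luo, \emph{A priori estimates for the compressible Euler equations for a liquid with free surface boundary and the incompressible limit}, Comm. Pure Appl. Math. 71 (2018).

\bibitem[LZ1]{LZ1} C.~Luo and J.~Zhang, \emph{Compressible gravity-capillary water waves with vorticity: local well-posedness, incompressible and zero-surface-tension limits}, arXiv:2211.03600.

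\bibitem[LZ2]{LZ2} T.~Luo and R.~Zhang, \emph{Hadamard local well-posedness for compressible liquids with a free surface}, arXiv:2609.40163.

\bibitem[RM]{RM} J.~Rauch and F.~Massey, \emph{Differentiability of solutions to hyperbolic initial-boundary value problems}, Trans. Amer. Math. Soc. 189 (1974).

\bibitem[Sc]{Sc} S.~Schochet, \emph{The compressible Euler equations in a bounded domain: existence of solutions and the incompressible limit}, Comm. Math. Phys. 104 (1986).

\bibitem[Ta]{Ta} S.~Tarama, \emph{Energy estimate for wave equations with coefficients in some Besov type class}, Electron. J. Differential Equations (2007), No.~85.

\bibitem[T]{T} Y.~Trakhinin, \emph{Local existence for the free boundary problem for nonrelativistic and relativistic compressible Euler equations with a vacuum boundary condition}, Comm. Pure Appl. Math. 62 (2009).

\bibitem[WZZ]{WZZ} W.~Wang, Z.~Zhang, and W.~Zhao, \emph{Well-posedness of the free boundary problem for the compressible Euler equations and the incompressible limit}, Commun. Math. Anal. Appl. 1 (2022).

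\bibitem[WZZZ]{WZZZ} C.~Wang, Z.~Zhang, W.~Zhao, and Y.~Zheng, \emph{Local well-posedness and break-down criterion of the incompressible Euler equations with free boundary}, arXiv:1507.02478.

\bibitem[Y]{Y} V.~I.~Yudovich, \emph{Non-stationary flows of an ideal incompressible fluid}, Zh. Vychisl. Mat. Mat. Fiz. 3 (1963).

\end{thebibliography}

\end{document}
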